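\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\amp}{amp}
\DeclareMathOperator{\gdim}{gdim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\gr}{gr}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
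\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\ha}{\widehat{\mathfrak a}}
\newcommand{\hA}{\widehat A}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fz}{\mathfrak z}
\newcommand{\ul}{\underline}
\newcommand{\ov}{\overline}
\begin{document}
\title{Degeneracy loci of Poisson structures on quadrics and other rational homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bondal conjectured that if $\pi$ is a Poisson structure on a Fano $n$-fold and $2k<n$, then the locus where $\pi$ has rank at most $2k$ has dimension at least $2k+1$. Work of Polishchuk, Gualtieri--Pym and Druel--Pereira--Pym--Touzet establishes this for $n\le 5$.

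We prove the conjecture for smooth quadrics of every dimension. More generally, on a rational homogeneous space of Picard number one with $q$-ample tangent bundle, we prove the bound whenever $2k+1\ge q$. This covers all ranks on quadrics and projective spaces, and the range $n-2k\le N$ on Grassmannians of subspaces of $\CC^N$. The Poisson structure is arbitrary.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\label{s1}

A holomorphic Poisson structure $\pi$ on a complex $n$-fold $X$ has \emph{degeneracy loci} $D_{2k}(\pi)=\{x\in X:\operatorname{rank}\pi_x\le 2k\}$. For a general bivector one would expect these to have codimension $\binom{n-2k}{2}$. Bondal \cite{Bond} predicted that on a Fano manifold the Jacobi identity makes them far larger; see also Beauville \cite[Conj.~4]{Beau} and Pym \cite[Conj.~4.11]{Pym}.

\begin{conj}[Bondal]
\label{conj}
If $X$ is Fano and $0\le 2k<n$, then $D_{2k}(\pi)$ has an irreducible component of dimension at least $2k+1$.
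\end{conj}

Polishchuk \cite{Poli} used Bott's vanishing theorem to treat the largest degeneracy locus in odd dimensions, which gives the conjecture for threefolds. Gualtieri and Pym \cite{GuPy} proved it for fourfolds by means of their modular residues. Recently Druel, Pereira, Pym and Touzet \cite{DPPT} treated the second largest locus in odd dimensions, and hence fivefolds. Aza \cite{Aza} gives further partial evidence.

In this paper we study rational homogeneous spaces $X$ of Picard number one. Our main result, Theorem \ref{main}, proves Bondal's bound for all $k$ with $2k+1\ge\amp X$, where $\amp X$ is the ampleness of $T_X$ in the sense of Sommese \cite{Somm}. Quadrics have $\amp X\le1$ and projective spaces have $\amp X=0$, so on these we get the whole of Conjecture \ref{conj}. We do not prove the conjecture for other Fano manifolds, or for $2k+1<\amp X$.

The main difficulty is that symplectic leaves need not be algebraic. If the bound fails, one finds a Poisson subvariety $Y$ whose regular part contains a complete subvariety $S$ of dimension at least two. The leaves in $Y$ may still be Zariski dense. The cohomological constraint used in \cite{DPPT} requires a closed positive current directed by the leaves, and we have no such current.

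Instead we study the formal neighbourhood of $Y$ in $X$. If $Y$ is chosen minimal, this neighbourhood is homogeneous under a Lie algebra $\fs$ of formal Poisson vector fields, which may be infinite-dimensional. A Lefschetz property along $S$ shows that each element of $\fs$ is a global rational vector field plus a Hamiltonian one, where the Hamiltonian may have poles. Hodge theory on $S$ then produces a $\CC^*$-action on $X$ preserving $\pi$.

We finish by induction, passing to an extremal fixed component of this action. When that component is small, we need a local statement about weighted homogeneous Poisson structures, Theorem \ref{graded}. It is proved by the same argument.

Several of the tools adapt known ideas. The construction of $\fs$ is a frame bundle version of Malgrange's Galois groupoid \cite{Malg}. The Lefschetz property is modelled on results of Ogus \cite{Ogus} and Faltings \cite{Falt} on formal neighbourhoods. The relations between Chern classes and Hamiltonians in \S\ref{s46} are analogues of those of Duistermaat--Heckman \cite{DuHe} and Dazord--Delzant \cite{DaDe}.

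Section \ref{s2} recalls what we need about Poisson structures and homogeneous spaces. The results are stated in \S\ref{s3} and proved in \S\ref{s4}.
\medskip

\noindent{\bf Conventions.} We work over $\CC$. The dimension of a closed set is the largest dimension of a component. Infinite-dimensional vector spaces are linearly compact, that is, inverse limits of finite-dimensional ones, and linear maps are continuous. Thus images are closed and surjections split, equivariantly for a reductive group. Likewise groups, bundles and torsors may be inverse limits. A function or form with values in a linearly compact space is understood through its composites with continuous functionals, each of which is defined at a finite level.

\section{Background material}
\label{s2}

\subsection{Invariant subschemes}
\label{s21}

We use schemes of finite type over $\CC$, over $\CC[[\tau]]=\CC[[\tau_1,\ldots,\tau_a]]$, or over the fraction field of $\CC[[\tau]]$. Vector fields may involve the $\partial/\partial\tau_i$, and the module of differentials is the coherent one, which includes the $d\tau_i$. The Jacobian criterion for regularity holds in this setting \cite[\S30]{Mats}.

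Suppose we are given a set of vector fields. A closed subscheme is \emph{invariant} if they preserve its ideal. The radical and the minimal primes of an invariant ideal are invariant \cite{Seid}. So are the Fitting ideals of any coherent sheaf to which the action of the vector fields lifts. This has the following consequence.

\begin{lem}
\label{simple}
Let $B$ be closed and invariant. Let $Y$ have least dimension among the integral invariant closed subschemes not contained in $B$. Then $Y\setminus B$ has no proper nonempty invariant closed subscheme, and every coherent sheaf on it to which the action lifts is locally free. In particular $Y\setminus B$ is regular.
\end{lem}

\subsection{Poisson structures}
\label{s22}

Write $H_f=\{f,-\}$ for the Hamiltonian vector field of $f$. We call $f$ a \emph{Casimir} if $H_f=0$. If $\xi$ is a Poisson vector field then $[\xi,H_f]=H_{\xi f}$. Given a volume form, the \emph{modular vector field} $V$ is the Poisson vector field defined by $Vf=\dv H_f$. For Poisson $\xi$ it satisfies
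\begin{equation}
[V,\xi]=H_{\dv\xi}.
\label{modular}
\end{equation}

Suppose $\pi$ has generic rank $2m>0$, and let $\Delta$ be the divisorial part of the zero scheme of $\pi^m$. Poisson vector fields preserve $\Delta$.

\begin{lem}
\label{bracket}
Let $\xi,\eta$ be local or formal Poisson vector fields with $\xi\wedge\pi^m=\eta\wedge\pi^m=0$. Then $[\xi,\eta]=H_f$, where $f\in\cO(\Delta)$ and $f\pi^m=\pm m\,\xi\wedge\eta\wedge\pi^{m-1}$.
\end{lem}

\begin{proof}
Write $\eta=\pi(\sigma)$ for a meromorphic $1$-form $\sigma$. As $\eta$ is Poisson, $d\sigma$ vanishes on $\im\pi$. So $[\xi,\eta]=\pi(L_\xi\sigma)=H_f$ with $f=\sigma(\xi)$. Contracting $\xi\wedge\pi^m=0$ with $\sigma$ gives the formula. It shows that $f\pi^m$ is regular, so $f\in\cO(\Delta)$.
\end{proof}

\begin{ex}
\label{cone}
Let $(X,\pi)$ be Poisson and Fano, and let $M$ be the total space of $K_X$ minus the zero section. Write $E$ for the Euler vector field. The canonical Poisson module structure on $K_X$ gives an $E$-invariant Poisson structure $\pi_M$ on $M$ lifting $\pi$ \cite{Poli}. The rank of $\pi_M$ exceeds that of $\pi$ by two where $E\in\im\pi_M$, and elsewhere the ranks are equal. Also $M$ has a canonical volume form, of weight one for $E$.
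\end{ex}

Bott's theorem \cite{Bott2} says that if a line bundle $L$ on a manifold has a holomorphic connection along a regular foliation of codimension $c$, then $c_1(L)^{c+1}=0$ in $H^{c+1}(\Omega^{c+1})$. The next lemma applies it as in \cite{Poli}.

\begin{lem}
\label{descent}
In Example \ref{cone}, if $\dim D_{2k}(\pi)\le 2k$ then $\dim D_{2k+2}(\pi_M)\le 2k+1$.
\end{lem}

\begin{proof}
Let $B$ be the preimage of $D_{2k}(\pi)$. It is enough to show $D_{2k+2}(\pi_M)\subseteq B$. If this fails, apply Lemma \ref{simple} inside $D_{2k+2}(\pi_M)$, to $E$ and the Hamiltonian fields, to get $Y$.

On $Y\setminus B$ both $\pi_M$ and $\pi$ have rank $2k+2$. So the symplectic foliation of the manifold $(Y\setminus B)/\CC^*$ is regular, say of codimension $c$, and $K_X$ has a connection along it. Cutting $Y/\CC^*$ by $2k+1$ general very ample divisors gives a smooth projective variety of dimension $c+1$ which misses $D_{2k}(\pi)$. As $-K_X$ is ample, this contradicts Bott's theorem.
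\end{proof}

\subsection{Rational homogeneous spaces}
\label{s23}

Let $X=G/P$ with $G$ simple and simply connected and $P$ a maximal parabolic subgroup. Each $T^*_xX$ is a subspace of $\fg^*$.

\begin{dfn}
For $0\ne\xi\in\fg^*$ put $X_\xi=\{x\in X:\xi\in T_x^*X\}$. The \emph{ampleness} $\amp X$ is the largest dimension of an $X_\xi$. Equivalently, it is the largest dimension of a subvariety on which $T_X$ has a trivial quotient line bundle. It is the least $q$ for which $T_X$ is $q$-ample \cite{Somm}.
\end{dfn}

If a closed subvariety $S\subseteq X$ meets every $X_\xi$ in a finite set, then $T_X|_S$ is ample, since the projectivization of $T^*X|_S$ maps finitely to that of $\fg^*$.

\begin{ex}
\label{ampex}
For the Grassmannian of $r$-planes $U\subset\CC^N$, the set $X_\xi$ is defined by $\im\xi\subseteq U\subseteq\ker\xi$. So $\amp X=(r-1)(N-r-1)=\dim X-N+1$.

For a quadric of dimension at least three, the cotangent vectors at $[v]$ have the form $\xi=v\wedge w$. So $X_\xi$ lies in a line, and $\amp X\le1$. Goldstein \cite{Gold} computes $\amp X$ in all cases.
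\end{ex}

\begin{lem}
\label{sink}
A nontrivial $\CC^*$-action on $X$ has a fixed component $X'\ne X$ whose conormal weights are all positive. It is either a point, or rational homogeneous of Picard number one with $\amp X'\le\amp X$. It is a Poisson submanifold for any invariant Poisson structure.
\end{lem}

\begin{proof}
Take $G$ to cover $\Aut(X)^0$. Up to conjugation and reparametrization, the action is by a dominant or antidominant cocharacter, and $X'$ is the orbit of the base point under its centralizer. This is a standard Levi subgroup, so $X'$ is given by a Dynkin subdiagram with at most one marked node. Since $T_{X'}$ is a direct summand of $T_X|_{X'}$, we have $\amp X'\le\amp X$. Finally $\pi$ has weight zero and all cotangent weights along $X'$ are nonnegative, so $\pi$ kills the conormal bundle.
\end{proof}

\section{The main results}
\label{s3}

\subsection{Degeneracy loci on homogeneous spaces}

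\begin{thm}
\label{main}
Let $X$ be a rational homogeneous space of Picard number one and dimension $n$, and let $\pi$ be a holomorphic Poisson structure on $X$. If $\amp X\le 2k+1\le n$, then $D_{2k}(\pi)$ has an irreducible component of dimension at least $2k+1$.
\end{thm}

Conjecture \ref{conj} is immediate for curves and surfaces, so Example \ref{ampex} gives:

\begin{cor}
Conjecture \ref{conj} holds for all smooth quadrics and all projective spaces. On a Grassmannian $X$ of subspaces of $\CC^N$, its bound holds for all $k\ge0$ with $0<\dim X-2k\le N$.
\end{cor}

The bound cannot be improved in general. For the Feigin--Odesskii structures studied in \cite{GuPy}, the degeneracy loci are the secant varieties of an elliptic normal curve, of dimension exactly $2k+1$.

\subsection{Degeneracy loci near an attracting fixed component}

Let $M=\Spec\CC[[\tau_1,\ldots,\tau_a]][x_1,\ldots,x_r]$, and let $E=\sum w_ix_i\,\partial/\partial x_i$ for positive integers $w_i$. Write $K$ for the fraction field of $\CC[[\tau]]$. For closed $Z\subseteq M$ put $\gdim Z=a+\dim Z_K$, where $Z_K$ is the generic fibre.

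\begin{thm}
\label{graded}
Let $\pi$ be an $E$-invariant Poisson structure on $M$, of rank at most $2l$ along $x=0$. If $2l\le a+r$, then $\gdim D_{2l}(\pi)\ge2l$.
\end{thm}

Here $\pi$ may involve the $\partial/\partial\tau_i$, so the $\tau_i$ need not be Casimirs.

\section{Proofs of the main results}
\label{s4}

Section \ref{s41} deduces both theorems from Proposition \ref{symmetry}, which is proved in \S\ref{s42}--\S\ref{s47}.

\subsection{Reduction to the existence of a symmetry}
\label{s41}

We consider two situations. In each we write $\pi$ for the Poisson structure on $M$, and put $B=D_{2l}(\pi)$.
\begin{itemize}
\item[(A)] $M,E,\pi,l$ satisfy the hypotheses of Theorem \ref{graded}, but $\gdim B<2l$.
\item[(B)] $M,E,\pi$ come from Example \ref{cone}, with $X$ as in \S\ref{s23}, and we have $\dim B<2l\le\dim M$ and $\amp X\le 2l-1$. In this case we set $a=0$.
\end{itemize}

In case (A) we need a way of moving to a generic point of the base.

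\begin{dfn}
Let $\fq\subset\CC[[\tau]]$ be a prime. Its residue field $\kappa(\fq)$ has the cardinality of the continuum, so there is a field embedding $\iota:\kappa(\fq)\to\CC$. Define an injective ring endomorphism of $\CC[[\tau]]$ by
\[
T_\fq(f)=\textstyle\sum_\nu\iota(\partial^\nu f\bmod\fq)\,\tau^\nu/\nu!.
\]
It commutes with the $\partial/\partial\tau_i$, and takes elements outside $\fq$ to units. By the Jacobian criterion, $T_\fq(\fq)$ generates a prime of the same height as $\fq$, with regular quotient.

We call base change by $T_\fq$ \emph{recentring at} $\fq$. It preserves situation (A), since on generic fibres it is a field extension.
\end{dfn}

\begin{prop}
\label{symmetry}
In case {\rm(A)}, after recentring finitely many times, there is a $\CC^*$-action on $M$ over $\CC[[\tau]]$ which preserves $\pi$ and $E$, and whose generator is not a multiple of $E$.

In case {\rm(B)}, there is a nontrivial $\CC^*$-action on $X$ preserving its Poisson structure.
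\end{prop}

\begin{proof}[Proof of Theorem \ref{graded}]
We use induction on $r$, the case $r=0$ being trivial. A counterexample puts us in case (A). Apply Proposition \ref{symmetry}, and choose the $x_i$ to be eigenvectors for the new action. Some combination $E'$ of its generator and $E$ has nonnegative integer weights, of which $r'$ are zero, with $0<r'<r$. Write $x=(x',x'')$, where $x'$ are the variables of weight zero. Then $M'=\{x''=0\}$ is a Poisson subscheme.

If $a+r'\ge2l$, the inductive hypothesis for $M'$ and $E$ gives $\gdim B\ge2l$. Otherwise $\pi$ has rank less than $2l$ along $M'$, and the inductive hypothesis applies to $\CC[[\tau,x']][x'']$ and $E'$. It gives $a+r'+\dim B_{K(x')}\ge2l$, so again $\gdim B\ge 2l$. Both conclusions contradict (A).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use induction on $n$. Suppose $\dim D_{2k}\le 2k$ on $X$. By Lemma \ref{descent} we are in case (B) with $l=k+1$. Proposition \ref{symmetry} and Lemma \ref{sink} give a Poisson submanifold $X'$. If $\dim X'\ge2k+1$, the inductive hypothesis for $X'$ gives a contradiction.

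Otherwise $M'=M|_{X'}$ has dimension less than $2l$. Lift the $\CC^*$-action to $M$, and multiply by a character so that it fixes $M'$. At a point of $M'$ choose formal coordinates $\tau$ of weight zero and $x$ of positive weights. By invariance, $\pi_M$ has coefficients in $\CC[[\tau]][x]$, and its rank along $x=0$ is at most $\dim M'$. Theorem \ref{graded} gives a component of its degeneracy locus of dimension at least $2l$. Being $\CC^*$-invariant, this component passes through the origin. So $\dim B\ge2l$, a contradiction.
\end{proof}

\subsection{A minimal invariant subscheme}
\label{s42}

From now on we are in case (A) or (B). Fix the volume form $d\tau\,dx$ in case (A), and the canonical one in case (B). Then $\dv E$ is a positive constant. Let $V$ be the modular field. `Invariant' will mean invariant under $E$, $V$ and all Hamiltonian fields. The set $B$ is invariant, $B\ne M$, and $E$ has no zeros outside $B$. A subscript $0$ on a scheme denotes its fibre over $\tau=0$.

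\begin{lem}
\label{choice}
After recentring in case {\rm(A)}, we have $\dim B_0\le 2l-1-a$, and there are invariant closed subschemes $Y\subseteq\widehat Y\subseteq M$ with the following properties.
\begin{itemize}
\item[\rm(a)] $\widehat Y\setminus B$ is smooth over $\CC[[\tau]]$. On it, $\im\pi$ and $\im\pi+\cO E$ are subbundles of constant rank of the tangent bundle.
\item[\rm(b)] $Y^\circ=Y\setminus B$ is integral and has no proper nonempty invariant closed subscheme. It is smooth over a regular closed subscheme of $\Spec\CC[[\tau]]$, and $Y^\circ_0$ is nonempty and irreducible.
\end{itemize}
\end{lem}

\begin{proof}
In case (B) take $Y=\widehat Y$ from Lemma \ref{simple}.

In case (A), apply Lemma \ref{simple} to $M_K$, and recentre at $\fq=0$. This is a base change along a map $K\to\CC[[\tau]]$. So it gives the bound on $\dim B_0$, and a subscheme $\widehat Y$ satisfying (a). Both persist under further recentring.

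Among all further recentrings, and all integral invariant $Y\subseteq\widehat Y$ not contained in $B$, choose one with $\dim Y=a+r-\operatorname{codim}Y$ least. Let $\fq$ be the image in $\Spec\CC[[\tau]]$ of the generic point of $Y$, and recentre at $\fq$. Let $\Lambda$ be the quotient of $\CC[[\tau]]$ by the ideal generated by $T_\fq(\fq)$. By Hensel's lemma $\kappa(\fq)\to\Lambda$ extends to an algebraic closure $\ov\kappa$.

Replace $Y$ by $Y_1\otimes_{\ov\kappa}\Lambda$, where $Y_1$ is an irreducible component of $Y_{\ov\kappa}$. This is a component of the base change of $Y$. It is integral and invariant, has the same dimension, and is not contained in $B$. So Lemma \ref{simple} applies to it. Thus $Y^\circ$ is regular, so $Y_1\setminus B$ is smooth, and (b) follows.
\end{proof}

\begin{dfn}
\label{test}
A \emph{test variety} is a smooth connected projective variety $S$ with a line bundle $L$ and a $\CC^*$-equivariant map $\widehat S\to Y_0^\circ$, constructed as follows. Here $\widehat S$ is $L^{-1}$ minus its zero section.

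In case (A), pull $\ov{Y^\circ_0}$ back under $x_i=u_i^{w_i}$ and take a dominating component. It is the cone over a subvariety of $\PP^{r-1}$. Resolve this subvariety, cut by $2l-1-a$ general hyperplanes, and put $L=\cO(1)$.

In case (B), cut $Y/\CC^*$ by $2l-1$ general hypersurfaces of large degree, and put $L=K_X^{-1}|_S$.

In both cases the bound on $\dim B_0$ ensures that $B$ is avoided. We also allow connected finite \'etale covers of such $S$.
\end{dfn}

Put $h=c_1(L)$, $d=\dim S$ and $c=\dim Y-(2l+2)$. As $\pi$ has rank at least $2l+2$ on $Y^\circ$, we have $c\ge0$, and
\begin{equation}
d=\dim Y_0^\circ+a-2l\ge c+2.
\label{dimS}
\end{equation}
The class $h$ is represented by a semipositive form which is positive on a dense open set. So it is nef and $h^d>0$.

In case (B), $T_X|_S$ is ample. To see this, note that containing a given positive-dimensional variety imposes more than $e$ conditions on hypersurfaces of degree $e$. So a general hypersurface of large degree cuts down all positive-dimensional components of all members of a given algebraic family. Apply this $2l-1\ge\amp X$ times, starting from the family $X_\xi$.

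\subsection{A bundle of formal frames}
\label{s43}

Fix a test variety and a point $y\in Y^\circ_0$ in the image of $\widehat S$. Let $\hO$ be the completed local ring of $M$ at $y$, and $\fw$ its Lie algebra of formal vector fields. A superscript $E$ denotes invariants of $E$. Put
\[
\fh=\{H_f:f\in\hO,\ Ef\in\CC\},\qquad \ff=\fh+\CC E+\CC V\subseteq\fw.
\]
The values at $y$ of elements of $\fh$ span $\im\pi_y$.

Let $\cF$ consist of $E$, $V$, and the \'etale locally defined fields $H_f$ and $H_u/u$ on $M\setminus B$, for $f$ of weight zero and $u$ a homogeneous unit. It has the same invariant subschemes as in \S\ref{s42}. Its germs at $y$ span a dense subspace of $\ff$.

A \emph{frame} at $m\in M$ is a formal isomorphism $\varphi:(M,y)\to(M,m)$. Let $\Fr_j\to M$ be the principal bundle of $j$-jets of frames, with structure group $J_j$. Let $\Fr=\varprojlim\Fr_j$, and let $\varphi_0$ be the identity frame. Vector fields on $M$ lift canonically to $\Fr_j$. Each $\xi\in\fw$ also defines a vector field $D_\xi$ on $\Fr$, characterized by
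\[
D_\xi(\varphi^*T)=L_\xi(\varphi^*T)
\]
for tensors $T$ on $M$. The $D_\xi$ trivialize the tangent bundle, satisfy $[D_\xi,D_\eta]=-D_{[\xi,\eta]}$, and commute with lifted vector fields. At $\varphi$ the lift of $v$ equals $D_{\varphi^*v}$.

Let $\cP_j$ be the smallest $\cF$-invariant closed subscheme of $\Fr_j|_{Y^\circ}$ containing $\varphi_0$, and let $\cP=\varprojlim\cP_j$.

\begin{lem}
\label{frames}
\begin{itemize}
\item[\rm(a)] $\cP\to Y^\circ$ is a principal bundle under a closed subgroup of $\varprojlim J_j$. There is a closed Lie algebra $\fs$, with $\ff\subseteq\fs\subseteq\fw$, such that the $D_\xi$ for $\xi\in\fs$ trivialize the tangent spaces of $\cP$.
\item[\rm(b)] Let $u$ be a regular function on $\cP$ near $\varphi_0$. If $D_{\xi_1}\cdots D_{\xi_i}u(\varphi_0)=0$ for all $i\ge0$ and $\xi_1,\ldots,\xi_i\in\ff$, then $u=0$.
\item[\rm(c)] Frames in $\cP$ preserve $\pi$, $E$, $\Delta$ and $\widehat Y$. Let $T$ be a tensor on $M$, with poles allowed along $\Delta$. Let $W$ be a closed $\ff$-stable space of formal tensors at $y$, with $L_\xi T\in W$ for all $\xi\in\ff$. Then $\varphi^*T-T\in W$ on $\cP$, and $L_\xi T\in W$ for all $\xi\in\fs$.
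\end{itemize}
\end{lem}

\begin{proof}
Let $Z$ be a minimal nonempty invariant closed subscheme of $\Fr_j|_{Y^\circ}$. As $\cO(J_j)$ is a union of finite-dimensional representations, $\cO_Z$ is a union of coherent $\cO_{Y^\circ}$-modules which contain $1$ and are stable under $\cF$. These modules, and their quotients by $\cO_{Y^\circ}$, are locally free by Lemma \ref{simple}. So $Z\to Y^\circ$ is faithfully flat. After translating by $J_j$ we may suppose $\varphi_0\in Z$, and then $Z=\cP_j$.

Thus $\cP_j$ has no proper nonempty invariant closed subscheme. As it has a $\CC$-point, its field of constants is $\CC$. By the usual Picard--Vessiot argument \cite[\S1.4]{PuSi}, every invariant closed subscheme of $\cP_j\times J_j$ is then the product of $\cP_j$ with a subscheme of $J_j$. Applied to $\cP_j\times_{Y^\circ}\cP_j$, this shows that $\cP_j$ is a principal subbundle. The image of $\cP_{j+1}$ in $\cP_j$ is an invariant principal subbundle, so it is all of $\cP_j$.

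By minimality, a function vanishes on $\cP$ if all its iterated derivatives along $\cF$ vanish at one point. This gives (b), since lifted fields commute with the $D_\xi$. It also shows that if $D_\xi$ is tangent to $\cP$ at one $\CC$-point, then it preserves the ideal of $\cP$. Define $\fs$ to be the set of such $\xi$. This proves (a).

For (c), apply (b) to $\varphi^*T-T$ modulo $W$. Do this first for $\pi$, for $E$, and for local equations of $\Delta$ and $\widehat Y$. The argument then makes sense for tensors with poles along $\Delta$ too.
\end{proof}

In particular $\fs$ consists of Poisson fields commuting with $E$, and $\fh$ is an ideal in it. Let $\vartheta$ be the $\fs$-valued $1$-form on $\cP$ with $\vartheta(D_\xi)=\xi$. Then $d\vartheta=\frac12[\vartheta,\vartheta]$.

Let $A$ be the identity component of the structure group of $\cP$. Let $Y'$ be the component of $(\cP/A)_0$ through $\varphi_0$. It is a finite \'etale cover of $Y_0^\circ$. Passing to covers, we take our test varieties with maps $\widehat S\to Y'$, and we choose the fixed one to pass through the image of $\varphi_0$.

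The $\CC^*$-action on $M$ lifts to $\cP$, with generator $D_E$. So the pullback $\cQ$ of $\cP$ to $\widehat S$ is a principal bundle over $S$ with group $\hA=A\times\CC^*$. The form $\vartheta$ identifies its Lie algebra with
\[
\ha=\{\xi\in\fs:\xi(y)\in\CC E(y)\}.
\]
Define $\epsilon:\ha\to\CC$ by $\xi(y)=\epsilon(\xi)E(y)$.

We regard $A$-modules $W$ as $\hA$-modules on which $\CC^*$ acts trivially, and write $\ul W$ for the associated bundle on $S$. So $\xi\in\ha$ acts on formal tensors by $L_{\xi-\epsilon(\xi)E}$.

Fix a Levi subgroup $R\subseteq\hA$ \cite{HoMo}. It is finite-dimensional, as the kernel of $A\to GL(T_yM)$ is pro-unipotent. Let $\fr$ be its Lie algebra and $\fz$ the centre of $\fr$. Chern classes of associated line bundles define a linear map $c_1:\fz^*\to H^2(S,\CC)$, with $c_1(\epsilon)=\pm h$. As $c_1$ is the transgression,
\begin{equation}
\begin{gathered}
c_1(\chi)=0\ \text{ if some closed $1$-form on $\cQ$ is}\\[-2pt]
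\text{cohomologous to $\chi$ on an $R$-orbit.}
\end{gathered}
\label{transg}
\end{equation}
For example, this holds if $\chi$ extends to a character of $\fs$.

Here is the form of Bott's vanishing theorem that we need.

\begin{lem}
\label{bott}
Let $\ov A$ be an algebraic quotient of $\hA$ such that $\fh\cap\ha$ maps to zero in $\Lie\ov A$. Then all characteristic classes in $H^{2d}(S,\CC)$ of the induced principal $\ov A$-bundle vanish.
\end{lem}

\begin{proof}
The map $\ha\to\Lie\ov A$ extends equivariantly to $\ha+\fh$, by zero on $\fh$. Locally on $S$, extend the associated bundle map to $\ul\fs$ and compose with $\vartheta$. This gives local holomorphic connections whose differences factor through the bundle $\cE$ associated to $\fs/(\ha+\fh)$. So the Atiyah class comes from $H^1(S,\cE^*\otimes\ul{\Lie\ov A})$.

On a compact K\"ahler manifold, characteristic classes are invariant polynomials in the Atiyah class \cite{Atiy}. Those of degree $d$ vanish, since $\operatorname{rank}\cE\le c<d$.
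\end{proof}

\subsection{A Lefschetz property along a test variety}
\label{s44}

Let $\cT=(\bigwedge^p\fw)(e\Delta)$ be the $A$-module of formal $p$-vector fields at $y$ with poles bounded by $e\Delta$, where $p,e\ge0$. A fibre of $\ul\cT$ is the space of such formal tensors at a point of $M$. Let $\Gamma=\Gamma(\cT)$ be the space of \emph{global} $E$-invariant tensors of this type on $M$. Taking germs embeds $\Gamma\otimes\cO_S$ in $\ul\cT$. Define
\[
\ov\cT=\{T\in\ul\cT:L_ET\in\Gamma\otimes\cO_S\}\big/(\Gamma\otimes\cO_S).
\]
Call an $\hA$-module \emph{neutral} if all its composition factors are characters $\chi$ with $c_1(\chi)=0$.

\begin{prop}
\label{lef}
\begin{itemize}
\item[\rm(i)] If $W$ is neutral, then every morphism $\ul W\to\ov\cT$ is zero.
\item[\rm(ii)] If $p=0$ and $W/W'$ is neutral, then every morphism $\ul{W'}\to\ov\cT$ extends to $\ul W$.
\item[\rm(iii)] Let $W\subseteq\cT$ consist of the tensors killed by $\fh$ and $E$. Then $\ul W\subseteq\Gamma\otimes\cO_S$. In particular, every element of $W$ is the germ of a global tensor.
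\end{itemize}
\end{prop}

\begin{proof}[Proof in case {\rm(A)}]
Choose a homogeneous equation for $\Delta$, and expand formal tensors at $m$ in powers of $\tau$ and $x-x(m)$. This writes $\ul\cT$ as a product of line bundles $L^i$, with all $i\le e_0$ for some $e_0\ge0$.

Let $\Pol$ be the product of the factors with $i\ge0$. Its fibres consist of the global tensors all of whose $E$-weights are nonpositive. As $L_E$ is invertible on the part of negative weight, $\ov\cT$ is the kernel of $L_E$ on $\ul\cT/\Pol$.

Let $\cE$ be a numerically trivial line bundle and $i<0$. By the Kawamata--Viehweg theorem, $\cE\otimes L^i$ has no cohomology in degrees less than $d$, and $d\ge2$. So (i) and (ii) hold with target $L^i$, and hence with target $\ul\cT/\Pol$. The extension in (ii) is killed by $L_E$, by (i). This proves (i) and (ii).

For (iii), filter $W$ by order of vanishing. We claim that there is $N_0$, independent of $j$, such that every map $\ul{\gr^jW}\to L^{-N}$ with $N\ge N_0$ is zero. Granting this, every map $\ul W\to L^{-N}$ is zero. So the fibres of $\ul W$ consist of tensors which are polynomial in $x$ after clearing poles, and (iii) follows.

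Suppose there is a nonzero such map. Choose an orbit closure $Z$ of $A$, in the space of lines in $\gr^jW$, such that the map is not identically zero on the associated bundle $S'\to S$ with fibre $Z$. As $A$ acts through $GL(T_yM)$, the dimension $d'$ of $S'$ is at most $d+(a+r)^2$.

Let $\nu$ be the first Chern class of the dual of the tautological line bundle on $S'$, and put $\mu=\nu+e_0h$. The bundle $\ul{\gr^jW}$ is a subbundle of a sum of $L^i$ with $i\le e_0$, so $\mu$ is nef. Also $\mu-(N+e_0)h$ is effective. So the numbers $m_i=\mu^{d'-i}h^i$ satisfy
\[
m_i\ge(N+e_0)m_{i+1}\ge0,\qquad m_d=\deg Z\cdot h^d>0.
\]
Therefore $m_0>0$, and
\[
\nu^{d'}=\sum_i\binom{d'}i(-e_0)^im_i\ge m_0\Bigl(2-\Bigl(1+\frac{e_0}{N+e_0}\Bigr)^{d'}\Bigr).
\]
This is positive for $N\ge N_0$, where $N_0$ does not depend on $j$. But the pushforward of $\nu^{d'}$ to $S$ is a characteristic class for the image of $\hA$ in $GL(\gr^jW)$, and $\fh\cap\ha$ kills $W$. So $\nu^{d'}=0$ by Lemma \ref{bott}. This proves the claim.
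\end{proof}

\begin{proof}[Proof in case {\rm(B)}]
Now $\ul{\cT^E}$ is the pullback to $S$ of the infinite jet bundle of a homogeneous vector bundle $\cV$ on $X$, and $\Gamma=H^0(X,\cV)$. If $p=0$ then $\cV$ is a nef line bundle, so $H^1(X,\cV)=0$. There is an exact sequence
\begin{equation}
0\longrightarrow\ul{\cT^E}/(\Gamma\otimes\cO_S)\longrightarrow\ov\cT\xrightarrow{\ L_E\ }\Gamma\otimes\cO_S\longrightarrow0,
\label{logseq}
\end{equation}
on which $\fg$ acts $\cO_S$-linearly. For large $j$ let $\cV_j$ be the quotient of $\ov\cT$ by the $E$-invariant jets vanishing to order $j$. It is a vector bundle of finite rank, and the kernel of $\cV_{j+1}\to\cV_j$ is $(\Sym^j\Omega^1_X\otimes\cV)|_S$.

Let $\cE$ be a vector bundle on $S$. As $T_X|_S$ is ample and $d\ge2$, Serre duality gives
\begin{equation}
H^i(S,\cE\otimes\Sym^j\Omega^1_X\otimes\cV)=0\qquad\text{for $i=0,1$ and $j\gg0$.}
\label{serre}
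\end{equation}
So $H^i(\cE\otimes\ov\cT)$ is a finite-dimensional $\fg$-module for $i=0,1$. We claim that
\begin{equation}
H^0(\cE\otimes\ov\cT)=0,\qquad\text{and}\qquad H^1(\cE\otimes\ov\cT)=0\ \text{ if $p=0$.}
\label{van}
\end{equation}

Let $U$ be a finite-dimensional $\fg$-module, and let $x\in X$ have stabilizer $P$. Write $\Lie P=\mathfrak l\oplus\mathfrak u$ for a Levi decomposition. The space $I$ of jets of $\cV$ at $x$ is coinduced from $\cV_x$. Shapiro's lemma, the Hochschild--Serre theorem and Bott's formula \cite{Bott1} give
\begin{align*}
H^*(\fg,U\otimes I)&=H^*(\mathfrak l)\otimes H^*(\mathfrak u,U\otimes\cV_x)^{\mathfrak l}\\
&=H^*(\mathfrak l)\otimes\bigl(U\otimes H^*(X,\cV)\bigr)^G.
\end{align*}
The centre of $\mathfrak l$ is one-dimensional. So Whitehead's lemmas show that $H^0(\fg,U\otimes I/\Gamma)=0$, and that if $p=0$ then $H^1(\fg,U\otimes I/\Gamma)\cong(U\otimes\Gamma)^G$.

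On $\fg$-finite formal tensors on $M$, the field $E$ acts as an element of the centre of $\mathfrak l$, and so semisimply. Hence such a tensor $T$ with $L_ET\in\Gamma$ has $L_ET=0$. This means that the connecting map $(U\otimes\Gamma)^G\to H^1(\fg,U\otimes I/\Gamma)$ of \eqref{logseq} is injective. For $p=0$ it is therefore bijective.

So the Chevalley--Eilenberg complex $C^\bullet(\fg,U\otimes\cE\otimes\ov\cT)$ is exact in degree $0$, and also in degree $1$ if $p=0$. This holds on fibres, and by homogeneity it holds for the complex of sheaves. Taking sections gives $(U\otimes H^0(\cE\otimes\ov\cT))^\fg=0$ for all $U$, so $H^0(\cE\otimes\ov\cT)=0$. If $p=0$, then $C^1/C^0\subseteq C^2$ has no sections, so $H^1(C^0)\to H^1(C^1)$ is injective. That is, $(U\otimes H^1(\cE\otimes\ov\cT))^\fg=0$ for all $U$. This proves \eqref{van}.

Numerically trivial line bundles $\cE$ form a bounded family, so \eqref{serre} holds uniformly for them. For large $j$ we get $H^0(\cE\otimes\cV_j)=0$. If $p=0$, the spaces $H^1(\cE\otimes\cV_j)$ form a decreasing chain with zero intersection. By semicontinuity and quasi-compactness they vanish for all these $\cE$ at once when $j$ is large. So (i) and (ii) hold with target $\cV_j$, with unique extensions, and we may pass to the limit.

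For (iii), $\ul{\gr^jW}$ is a subbundle of $(\Sym^j\Omega^1_X\otimes\cV)|_S$, which has ample dual for large $j$. If $\gr^jW$ were nonzero, the dual of its determinant bundle would be ample, contrary to Lemma \ref{bott}. So $W$ is finite-dimensional, and we apply \eqref{van} with $\cE=\ul W^*$.
\end{proof}

\subsection{Hamiltonians with poles}
\label{s45}

Put $\cM=\hO(\Delta)$, and let $\cC$ be the space of Casimirs in $\cM^E$. Define closed ideals $\fs_2\subseteq\fs_1$ of $\fs$ by
\[
\fs_1=\{\xi\in\fs:\xi\wedge\pi^m=0\},\qquad\fs_2=\fs\cap H(\cM^E).
\]

The elements of $\cC$ are killed by $\ff$. So are the tensors $\xi\wedge\pi^m$ for $\xi\in\fs$, by \eqref{modular}. By Proposition \ref{lef}(iii) they are all global, so by Lemma \ref{frames}(c) they are killed by $\fs$. Together with Lemma \ref{bracket}, this gives
\begin{equation}
\fs\cdot\cC=0,\qquad[\fs,\fs]\subseteq\fs_1,\qquad[\fs_1,\fs_1]\subseteq\fs_2.
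\label{meta}
\end{equation}

\begin{prop}
\label{global}
There is a linear map $\beta:\fs/\fs_2\to\cC$ with the following property. For each $\eta\in\fs$ there are $N\in\Gamma(\fw(\Delta))$ and a $\CC^*$-invariant regular function $f:\cP\to\cM$ such that
\begin{equation}
\varphi^*N=\eta-H_{f(\varphi)},\qquad Ef(\varphi)=\beta(\eta).
\label{lift}
\end{equation}
Moreover $[\fs,\fs]\subseteq\fs_2$.
\end{prop}

\begin{proof}
By \eqref{meta}, the composition factors of $\fs/\fs_2$ are killed by $\ha\cap\fs_1$, which contains $[\ha,\ha]$. So they are characters, and they extend to characters of the abelian Lie algebra $\fs/\fs_1$. By \eqref{transg}, $\fs/\fs_2$ is neutral.

Taking Hamiltonians defines a map $\ul{\fs_2}\to\ov\cM$, since $\ul\cC$ maps to zero in $\ov\cM$. By Proposition \ref{lef}(ii) it extends to $\lambda:\ul\fs\to\ov\cM$. By Proposition \ref{lef}(i), $H\circ\lambda$ is the natural map $\ul\fs\to\ov{\fw(\Delta)}$. In the frame $\varphi_0$ this says that $\eta=N+H_{f_0}$, where $N$ is global and $f_0\in\cM$ represents $\lambda(\eta)$. Put $\beta(\eta)=Ef_0$. It lies in $\cC$, as $\eta$ and $N$ commute with $E$.

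For $\xi\in\fs$ we have $\xi f_0\in\cM^E$, because $\xi$ kills $Ef_0$. For $\xi\in\ff$ we also have $[\xi,\eta]\in H(\hO^E)$, so $[\xi,N]\in H(\cM^E)$. Lemma \ref{frames}(c) now shows that $\varphi^*N-N$ and $[\fs,N]$ lie in $H(\cM^E)$. The first statement gives $f$, using a linear section of $\cM^E\to H(\cM^E)$. The second gives $[\fs,\eta]\subseteq\fs_2$.
\end{proof}

Choose an $R$-equivariant section $\jmath:\fs_2\to\cM^E$ of $H$. Choose an $R$-invariant complement $\fn$ to $\fs_2$ in $\fs$, with $\fr=(\fr\cap\fs_2)\oplus(\fr\cap\fn)$. Then $R$ acts trivially on $\fn$. Define a skew pairing $\gamma:\fs\times\fs\to\cM^E$ by
\[
\gamma(\xi,\eta)=\xi\,\jmath(\eta)\quad\text{for $\eta\in\fs_2$,}\qquad\gamma(\xi,\eta)=\jmath[\xi,\eta]\quad\text{for $\xi,\eta\in\fn$.}
\]
Then $\gamma(\xi,\eta)$ is a Hamiltonian for $[\xi,\eta]$.

\begin{prop}
\label{kappa}
The expression
\[
\kappa(\xi,\eta,\eta')=\xi\gamma(\eta,\eta')+\eta\gamma(\eta',\xi)+\eta'\gamma(\xi,\eta)
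\]
vanishes identically on $\fs$.
\end{prop}

\begin{proof}
By \eqref{meta}, $\kappa$ depends only on $\gamma$ modulo $\cC$. Modulo $\cC$ we have
\[
\gamma(\eta,H_u)=\eta u\ \text{ for $H_u\in\fh$,}\qquad\gamma(\eta,E)=0,\qquad\gamma(\eta,V)=-\dv\eta.
\]
Also $H_u\gamma(\eta,\eta')=-[\eta,\eta']u$ and $V\gamma(\eta,\eta')=\dv[\eta,\eta']$. Substituting shows that $\kappa(\xi,\eta,\eta')=0$ for $\xi\in\ff$.

For functions on $\cP$ with values in formal tensors, put $\nabla_\xi=D_\xi-L_\xi$. This kills $\varphi^*T$ for every global $T$. Take $N,f$ and $N',f'$ as in \eqref{lift} for $\eta$ and $\eta'$. Applying $\nabla_\xi$ to \eqref{lift} gives
\begin{equation}
\nabla_\xi f+\gamma(\xi,\eta)\in\cC,
\label{nabla}
\end{equation}
and similarly for $f'$. Define
\[
\Psi=\gamma(\eta,\eta')-\eta f'+\eta'f+\{f,f'\}.
\]
It takes values in $\hO(4\Delta)^E$, and $H_\Psi=\varphi^*[N,N']$. So $\Psi$ is $\hA$-equivariant up to $E$-invariant Casimirs. By Proposition \ref{lef}(iii) it defines a section of $\ov{\hO(4\Delta)}$, and this section is zero by Proposition \ref{lef}(i). Thus $\Psi(\varphi_0)$ is the germ of a global rational function $\Phi$.

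Using \eqref{nabla} we compute
\begin{align*}
\nabla_\xi\Psi={}&-\xi\gamma(\eta,\eta')+[\xi,\eta]f'+\eta\gamma(\xi,\eta')-[\xi,\eta']f-\eta'\gamma(\xi,\eta)\\
&-\{\gamma(\xi,\eta),f'\}-\{f,\gamma(\xi,\eta')\}\\
={}&-\kappa(\xi,\eta,\eta').
\end{align*}
So $u=\varphi^*\Phi-\Psi$ satisfies $u(\varphi_0)=0$, and $D_\xi u=\xi u$ for $\xi\in\ff$. Lemma \ref{frames}(b) gives $u=0$. Hence $\kappa(\xi,\eta,\eta')=\nabla_\xi u=0$ for all $\xi\in\fs$.
\end{proof}

\subsection{Applying Hodge theory}
\label{s46}

Fix a functional $\ell:\cC\to\CC$ which is evaluation at $y$ on $\cC\cap\hO$. Put
\[
b(\xi,\eta)=\ell\bigl(\gamma(\xi,\eta)-\jmath[\xi,\eta]\bigr).
\]
The cyclic sum of $b([\xi,\eta],\eta')$ is $-\ell\kappa=0$. So $b$ is an $R$-invariant $2$-cocycle on $\fs$.

For $z\in\fr$ put $\alpha_z=b(-,z)$. As $\jmath$ is equivariant, $\alpha_z$ vanishes on $\fs_2$, so it is a character of $\fs$. By the choice of $\fn$ it vanishes on $\fr$. By invariance it is zero for $z\in[\fr,\fr]$.

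For a test variety $S$, let $\fz_S\subseteq\fz$ be the annihilator of the kernel of $c_1:\fz^*\to H^2(S,\CC)$. Since $\fs/\fs_2$ is abelian, \eqref{transg} shows that $\fz_S\subseteq\fs_2$.

\begin{prop}
\label{exact}
Let $S$ be any test variety. Then $\alpha_z=-\epsilon(z)\,\ell\beta$ for all $z\in\fz_S$, and the closed $1$-form $\ell\beta(\vartheta)$ is exact on $\cQ$.
\end{prop}

\begin{proof}
Let $\eta\in\fn$, and take $f$ as in \eqref{lift}. By \eqref{nabla}, the formula $\sigma(D_\xi)=\nabla_\xi f+\gamma(\xi,\eta)$ defines a $\cC$-valued $1$-form $\sigma$ on $\cP$. We have $[\nabla_\xi,\nabla_{\xi'}]=-\nabla_{[\xi,\xi']}$, and $\nabla=D$ on $\cC$-valued functions. Therefore
\[
d\sigma(D_\xi,D_{\xi'})=-\xi\gamma(\xi',\eta)+\xi'\gamma(\xi,\eta)+\gamma([\xi,\xi'],\eta)=-\kappa(\xi,\xi',\eta)=0.
\]

As $R$ fixes $\eta$, the function $f$ is equivariant along an $R$-orbit, up to a regular $\cC$-valued function. So on that orbit $\ell\sigma$ is cohomologous to the invariant form
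\[
z\longmapsto-\epsilon(z)\,\ell(Ef)+b(z,\eta)=-\epsilon(z)\,\ell\beta(\eta)-\alpha_z(\eta).
\]
By \eqref{transg} this vanishes on $\fz_S$, which proves the first statement. Since $h\ne0$, some $z\in\fz_S$ has $\epsilon(z)\ne0$. Hence $\ell\beta$ vanishes on $\fr$.

Choose a smooth reduction of $\cQ$ to $R$, and an $R$-invariant splitting $\fs=\fr\oplus\fm$. On the reduction, $\vartheta_\fr$ is a connection. The forms $\alpha_z(\vartheta)$, $\ell\beta(\vartheta)$ and $b(\vartheta_\fm,\vartheta_\fm)$ descend to $S$. Extend a basis of $\fz_S$ to a basis $z_i$ of $\fz$, and let $\vartheta^i$ be the corresponding components of $\vartheta_\fr$. Then
\[
\tfrac12b(\vartheta,\vartheta)=\tfrac12b(\vartheta_\fm,\vartheta_\fm)+\textstyle\sum_i\alpha_{z_i}(\vartheta)\wedge\vartheta^i.
\]
The left side is closed. The form $d\vartheta^i$ represents $c_1(z_i^*)$ up to a universal constant. So $\sum_i[\alpha_{z_i}(\vartheta)]\cup c_1(z_i^*)=0$ in $H^3(S,\CC)$. Only the $z_i$ in $\fz_S$ contribute, and the first statement turns this into
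\[
[\ell\beta(\vartheta)]\cup h=0.
\]

Cup product with $h$ is injective on $H^1(S,\CC)$. Indeed it respects Hodge types, and $\sqrt{-1}\int_S\theta\wedge\ov\theta\wedge h^{d-1}>0$ for every nonzero holomorphic $1$-form $\theta$, where $d\ge2$ by \eqref{dimS}. So $\ell\beta(\vartheta)$ is exact on $S$. It is then exact on $\cQ$, which is homotopy equivalent to its reduction.
\end{proof}

\subsection{Completing the proof of Proposition \ref{symmetry}}
\label{s47}

Return to the fixed test variety $S$. Let $\fk$ be the Lie algebra of the kernel of the action of $\hA$ on
\[
\fs/H(\hO^E)\ \oplus\ T_y\widehat Y/\im\pi_y.
\]
Then $\fh\cap\ha\subseteq\fk$. On the first summand this holds because $[\fh,\fs]\subseteq H(\hO^E)$. For the second, let $\xi\in\fh\cap\ha$. If $\epsilon(\xi)\ne0$ then $E(y)\in\im\pi_y$, so $E$ is tangent to the leaves throughout $\widehat Y\setminus B$ by Lemma \ref{choice}(a). In any case $\xi-\epsilon(\xi)E$ is tangent to this regular foliation and vanishes at $y$. So it acts trivially on the normal space to the leaf.

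\begin{lem}
There is $z\in\fz_S\cap\fk$ with $\epsilon(z)=1$. It satisfies $(\dv z)(y)=0$.
\end{lem}

\begin{proof}
Suppose $\epsilon$ vanishes on $\fz_S\cap\fk$. Then some $\chi\in\fz^*$ equals $\epsilon$ on $\fz_S$ and vanishes on $\fz\cap\fk$. As $\fk$ is the Lie algebra of a closed normal subgroup, $\chi$ comes from a torus quotient of $\hA$ which kills $\fk$. Lemma \ref{bott} gives $c_1(\chi)^d=0$. But $c_1(\chi)=\pm h$, a contradiction.

The Jacobian of $\varphi$ at $y$ is an invertible function on $\cQ$. Its logarithmic differential restricts on fibres to $\xi\mapsto(\dv\xi)(y)$. By \eqref{transg} this character vanishes on $\fz_S$.
\end{proof}

Fix such a $z$, and put $t=\jmath(z)$. The element $z$ acts semisimply, and $[z,\fs]\subseteq H(\hO^E)$. So for $\xi\in\fs$ we can write $[\xi,z]=H_{zu}$ with $u\in\hO^E$. Equivariance of $\jmath$ gives $\jmath[\xi,z]=zu$, which vanishes at $y$. Hence
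\begin{equation}
\xi t-zu\in\cC,\qquad\ell(\xi t-zu)=\alpha_z(\xi),\qquad(zu)(y)=0.
\label{xit}
\end{equation}

\begin{lem}
There are a global $E$-invariant Poisson vector field $N$ on $M$, without poles, and a regular function $g:\cP\to\hO^E$, such that $\varphi^*N=z-H_{g(\varphi)}$. The $1$-form $\omega$ on $\cP$ defined by $\omega(D_\xi)=(\xi g)(y)$ descends to a $\CC^*$-invariant form on $\cP/A$, whose restriction to $Y'$ is zero.
\end{lem}

\begin{proof}
Put $W'=(\hO^E+\cC)/\cC$ and $W=W'+\CC t$. By \eqref{xit}, $W$ is an $A$-module and $A$ acts trivially on $W/W'$. By Proposition \ref{lef}(iii) there is a natural map $\ul{W'}\to\ov{\hO}$, and by (ii) it extends to $\ul W$. By (i), its composite with $\ov{\hO}\to\ov\cM$ is the natural map. So $t=g_0+F$, with $g_0\in\hO^E$ and $F\in\Gamma(\cM)$.

Put $N=H_F$. Its germ $z-H_{g_0}$ at $y$ has no poles. So $\xi F\in\hO^E$ for $\xi\in\ff$, since $H_uF=-Nu$, $EF=0$ and $VF=\dv N$. By Lemma \ref{frames}(c), $g(\varphi)=t-\varphi^*F$ lies in $\hO^E$, and so does $\xi t$ for all $\xi\in\fs$. Now $\varphi^*N=z-H_{g(\varphi)}$ has no poles in any frame. It defines a section of $\ov\fw$, which is zero by Proposition \ref{lef}(i). So $N\in\Gamma(\fw)$.

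By \eqref{xit} and the choice of $\ell$, we have $(\xi t)(y)=\alpha_z(\xi)$. Also $D_\xi g=\xi g-\xi t$. Evaluating at $y$ and using Proposition \ref{exact} gives
\[
\omega=d\bigl(g(y)\bigr)+\alpha_z(\vartheta)=d\bigl(g(y)\bigr)-\ell\beta(\vartheta).
\]
So $\omega$ is closed. It vanishes on $\ha$, so it descends to a $\CC^*$-invariant form on $\cP/A$, and to a holomorphic $1$-form on every test variety.

On any test variety, the pullback of this form to $\cQ$ is exact by Proposition \ref{exact}. As $\hA$ is connected, the form is exact on the test variety, and so is zero there. A nonzero $\CC^*$-basic $1$-form on $Y'$ is nonzero on some test variety, since these are general complete intersections. So $\omega|_{Y'}=0$.
\end{proof}

We now correct $N$ by Hamiltonian fields of functions of $\tau$. In case (B) these corrections are zero.

By Lemma \ref{choice}(b), the conormal bundle of $Y'$ in $\cP/A$ is trivialized by some of the $d\tau_i$. Every $\CC^*$-invariant regular function on $Y'$ is constant, as its differential vanishes on all test varieties. So there is a linear function $f_1(\tau)$ such that $\omega=df_1$ at all points of $Y'$. Since $z(y)=E(y)$, the field
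\[
N_1=N+H_{f_1}-E
\]
vanishes along $Y_0^\circ$. Its germ at $y$ is $(z-E)-H_{g_0-f_1}$, where $d(g_0-f_1)$ kills $T_yY$. As $V$ is tangent to $Y$,
\begin{equation}
(\dv N_1)(y)=(\dv z)(y)-\dv E-V(g_0-f_1)(y)=-\dv E\ne0.
\label{trace}
\end{equation}

\smallskip\noindent{\bf Case (B).} The field $N_1$ is the canonical lift of some $\xi$ in the Lie algebra of the algebraic group $\Aut(X,\pi)$, plus a multiple of $E$. Suppose $\xi$ is nilpotent. Then the multiple is zero, since $N_1(y)=0$. So $N_1$ preserves the volume form, contrary to \eqref{trace}. Thus $\xi$ is not nilpotent, and $\Aut(X,\pi)$ contains a copy of $\CC^*$.

\smallskip\noindent{\bf Case (A).} We have $z\in\fk$ and $H_{g_0-f_1}\in\fh\cap\ha$. So the linearization of $N_1$ at $y$ maps $T_y\widehat Y$ into $\im\pi_y$. On the symplectic vector space $\im\pi_y$ it is the Hamiltonian field of a quadratic form. Since $N_1$ vanishes along $Y_0^\circ$, the kernel of this form contains $\im\pi_y\cap\ker d\tau$. So the form is the restriction of a quadratic form $f_2(\tau)$.

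Put $N_2=N_1-H_{f_2}$. It vanishes at $y$, it satisfies \eqref{trace}, and its linearization on $T_y\widehat Y$ has square zero. Being $E$-invariant, $N_2$ induces a derivation of $\CC[[\tau]]$ which vanishes at $\tau=0$. This derivation has nilpotent linear part, as $T_y\widehat Y$ surjects onto the tangent space of the base.

Take the Jordan decomposition of $N_2$ on the graded pieces of $\CC[[\tau]][x]$, which are finite $\CC[[\tau]]$-modules. The semisimple part is a Poisson derivation. It commutes with $E$, kills $\CC[[\tau]]$, and vanishes at $y$. It is nonzero by \eqref{trace}.

Its eigenvalues generate a finitely generated subgroup of $\CC$. A nonzero homomorphism from this subgroup to $\mathbb Z$ defines a nontrivial $\CC^*$-action on $M$ over $\CC[[\tau]]$, which preserves $\pi$ and $E$ and fixes $y$. As $E(y)\ne0$, its generator is not a multiple of $E$.

This proves Proposition \ref{symmetry}, and with it Theorems \ref{main} and \ref{graded}.\qed

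\begin{rem}
In case (B), homogeneity of $X$ and the bound on $\amp X$ enter the proof of Proposition \ref{symmetry} only through Proposition \ref{lef}. On a general Fano manifold $T_X|_S$ need not be ample, and we have no substitute for that proposition.
\end{rem}

\end{document}
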